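\documentclass[11pt]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{exmpl}[theorem]{Example}

\newcommand{\la}{\lambda}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\Pk}{\mathcal P^k}
\newcommand{\cX}{\mathcal X}
\newcommand{\cU}{\mathcal U}
\newcommand{\cC}{\mathcal C}
\newcommand{\Sch}{\mathbb S}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rk}{rk}

\title{Graded affine Schubert calculus and\\ the coproduct of $k$-Schur functions}
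\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove two positivity conjectures for the $k$-Schur functions with parameter $t$. The coproduct of a $k$-Schur function is $k$-Schur positive, and the product of a $k$-Schur function and an $l$-Schur function is $(k+l)$-Schur positive. The first is a special case of a theorem on the type-$A$ affine flag variety: every Schubert structure constant has a $t$-analogue with nonnegative coefficients, the character of loop rotation on a vector space attached to the intersection.

\medskip
Nous d\'emontrons deux conjectures de positivit\'e, sur le coproduit et sur le produit des fonctions $k$-Schur \`a param\`etre $t$. La premi\`ere d\'ecoule d'un $t$-analogue positif du calcul de Schubert sur la vari\'et\'e de drapeaux affine de type $A$.
\end{abstract}

\section{Introduction}

The $k$-Schur functions $s_\la^{(k)}[X;t]$ go back to the work of \cite{LLM03} on Macdonald's positivity conjecture. At $t=1$ they represent the Schubert classes in the homology of the affine Grassmannian of $SL_{k+1}$ \cite{Lam08}. The dual basis represents cohomology, and consists of the generating functions of $k$-tableaux \cite{LM08} or of affine Bruhat counter-tableaux \cite{DM12}. A recurring aim, in \cite{DM12,DM13} among other places, has been to carry this Schubert calculus over to generic $t$, where it meets Hall-Littlewood polynomials. The basic property of a Schubert calculus is that its structure constants are nonnegative. The graded form of this property was conjectured in \cite{LLM03,LM03}:
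\begin{equation}\label{coprod}
s_\la^{(k)}[X+Y;t]=\sum_{\mu,\nu} g_{\mu\nu}^\la(t)\,s_\mu^{(k)}[X;t]\,s_\nu^{(k)}[Y;t]
\qquad\text{with}\quad g_{\mu\nu}^\la(t)\in\N[t]\,.
\end{equation}
We prove \eqref{coprod} for all $k$ and $\la$ (Theorem~\ref{thm:coprod}). We also prove a companion conjecture recorded in \cite[Ch.~2, \S4]{LLM14}, that
\begin{equation}\label{prod}
s_\la^{(k)}[X;t]\,s_\mu^{(l)}[X;t]\ \in\ \sum_\nu \N[t]\,s_\nu^{(k+l)}[X;t]
\end{equation}
(Theorem~\ref{thm:prod}). Throughout, $s^{(k)}_\la[X;t]$ is the function defined by $k$-split polynomials \cite{LM03}, by strong tableaux \cite{LLMS10}, or by raising operators \cite{Che10}. These three definitions agree \cite{BMPS19,BMPS20}.

At $t=1$ both statements follow from geometry. For generic $t$, the dual Pieri rules of \cite{BMPS19} give \eqref{coprod} when $\nu$ is a row or a column. The obstacle in general is that $g^\la_{\mu\nu}(1)$ counts the points in an intersection of generic translates of Schubert varieties. Translating destroys the loop rotation symmetry that ought to supply the grading.

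Our result is not confined to the Grassmannian. Let the affine symmetric group permute variables $x_j$, $j\in\Z$, subject to $x_{j+n}=t\,x_j$. Divided differences then single out a basis $\{\sigma_u\}$ of $\Q(t)[x_1,\dots,x_n]/(x_1\cdots x_n)$. We prove that
\begin{equation}\label{flag}
\sigma_u\,\sigma_v=\sum_w c_{uv}^w(t)\,\sigma_w
\qquad\text{with}\quad c_{uv}^w(t)\in\N[t,t^{-1}]\,,
\end{equation}
where $c^w_{uv}(1)$ is the Schubert structure constant of the affine flag variety (Theorem~\ref{thm:main}). The Grassmannian case of \eqref{flag} is \eqref{coprod}.

The proof replaces each opposite Schubert variety of codimension $e$ by a complex built from $e$-fold tensors of tautological bundles (\S\ref{sec:complex}). A Bott-Samelson variety of dimension $d$ carries a line bundle that kills the cohomology of all tensors of degree less than $d$ (\S\ref{sec:tensor}), and translating a complex changes it only in lower degree. One cohomology space can therefore be computed in two ways. Generic translates show that it lies in cohomological degree zero. The untranslated complexes show that it carries the loop rotation, with character $c_{uv}^w(t)$.

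\section{$k$-Schur Functions}

Fix $k\ge1$ and put $n=k+1$. Let $\Pk$ be the set of partitions with no part larger than $k$. We write $\langle\,,\rangle$ for the Hall inner product and $\omega$ for the involution $s_\la\mapsto s_{\la'}$.

\begin{defn}\label{def:kschur}
For $\la\in\Pk$ with $m$ parts, let $\Psi=\{(i,j): 1\le i<j\le m,\ j>k-\la_i+i\}$. The \emph{$k$-Schur function} $s^{(k)}_\la=s^{(k)}_\la[X;t]$ is determined by requiring, for every symmetric function $f$, that
\[
\langle s^{(k)}_\la,f\rangle=[y_1^{\la_1}\cdots y_m^{\la_m}]\;
f(y_1,\dots,y_m)\,\frac{\prod_{i<j}(1-y_j/y_i)}{\prod_{(i,j)\in\Psi}(1-t\,y_j/y_i)}\,,
\]
where the denominators are expanded as geometric series.
\end{defn}

This is the raising operator formula of \cite{Che10,BMPS19}. At $t=0$ it gives $s_\la$. Hence the $s_\la^{(k)}$ are linearly independent, and a $\Z[t^{\pm1}]$-combination of them with no pole at $t=0$ has coefficients in $\Z[t]$. The same holds for the products $s^{(k)}_\mu[X;t]\,s^{(k)}_\nu[Y;t]$. It thus suffices to prove \eqref{coprod} and \eqref{prod} with $\N[t^{\pm1}]$ in place of $\N[t]$.

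\subsection{Graded Schubert Classes}

The affine symmetric group $\tilde S_n$ consists of the bijections $w$ of $\Z$ with $w(i+n)=w(i)+n$ and $\sum_{i=1}^n(w(i)-i)=0$. Its generator $s_i=s_{i+n}$ exchanges $i$ and $i+1$ periodically, and
\begin{equation}\label{length}
\ell(w)=\#\{(p,r): 1\le r\le n,\ p<r,\ w(p)>w(r)\}\,.
\end{equation}
Let $R=\Q(t)[x_1,\dots,x_n]$ and define $x_j$ for all $j\in\Z$ by $x_{j+n}=t\,x_j$. The group acts by $w(x_j)=x_{w(j)}$. For $i\in\Z$ set
\[
\partial_i=\frac{1-s_i}{x_i-x_{i+1}}\,.
\]
Any $n$ consecutive variables generate $R$ freely and $\partial_{i+n}=t^{-1}\partial_i$. So the $\partial_i$ satisfy the nil-Coxeter relations up to powers of $t$. For each $w$, fix a reduced word $(i_1,\dots,i_d)$ with letters in $\Z$ and put $\partial_w=\partial_{i_1}\cdots\partial_{i_d}$. Another choice multiplies $\partial_w$ by a power of $t$.

The product $x_1\cdots x_n$ is invariant, so these operators act on
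\[
\mathcal H=R/(x_1\cdots x_n)\,.
\]
Plethystic substitution in $R$ and in $\mathcal H$ is defined by letting $p_r[\,\cdot\,]$ send $t$ to $t^r$ and $x_j$ to $x_j^r$.

\begin{theorem}\label{thm:main}
The ring $\mathcal H$ has a unique basis $\{\sigma_u\}_{u\in\tilde S_n}$ such that $\sigma_u$ is homogeneous of degree $\ell(u)$ and $\partial_w\sigma_u=\delta_{uw}$ whenever $\ell(w)=\ell(u)$. Moreover:
\begin{enumerate}
\item Its structure constants $c^w_{uv}(t)$ lie in $\N[t^{\pm1}]$, and $c^w_{uv}(1)$ is the Schubert structure constant for the cohomology of the affine flag variety of $SL_n$.
\item For every partition $\rho$, the plethysm $s_\rho[\sigma_u]$ is an $\N[t^{\pm1}]$-combination of the $\sigma_w$.
\end{enumerate}
\end{theorem}

The proof is given in \S\ref{sec:coprod}.

\subsection{Divided Differences and $k$-Schur Functions}

An element $w$ is \emph{Grassmannian} if $w(1)<\dots<w(n)$. Such elements are in bijection with $\Pk$ \cite{LM05}. The element $w_\la$ has the reduced word that lists the contents $\la_j-j,\dots,2-j,1-j$ of row $j$, for $j=m,\dots,1$ in turn. We always use this word for $w_\la$, so that
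\[
\partial_{w_\la}=D_m\cdots D_1\,,\qquad D_j=\partial_{\la_j-j}\cdots\partial_{2-j}\,\partial_{1-j}\,.
\]
Put
\[
\eta_i=\frac{x_{i+1}+\dots+x_{i+n}}{1-t}\,.
\]
Then $\eta_{i-1}=\eta_i+x_i$, and $f[\pm\eta_i]$ is fixed by $s_j$ whenever $j\not\equiv i \pmod n$.

\begin{prop}\label{prop:dd}
If $\la\in\Pk$ and $f$ is homogeneous of degree $|\la|$, then $\partial_{w_\la}f[-\eta_0]=\langle s^{(k)}_\la,f\rangle$.
\end{prop}

\begin{proof}
Let $\Pi_{a,b}(y)=\prod_{q=a}^b(1-x_q/y)^{-1}$. If $0\le b-a<n$, then $\partial_{b-1}\cdots\partial_a\,x_a^r=h_{r-b+a}(x_a,\dots,x_b)$. Hence
\begin{equation}\label{onerow}
\partial_{b-1}\cdots\partial_a\,p(x_a)=[y^{b-a}]\ p(y)\,\Pi_{a,b}(y)
\end{equation}
for every polynomial $p$ whose coefficients are fixed by $s_a,\dots,s_{b-1}$.

Set $b(i,j)=\min(\la_i+1-i,\,n-j)$. We claim that $D_j\cdots D_1f[-\eta_0]$ is the coefficient of $y_1^{\la_1}\cdots y_j^{\la_j}$ in
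\[
f[-\eta_{-j}+y_1+\dots+y_j]\;
\frac{\prod_{i<i'\le j}(1-y_{i'}/y_i)}{\prod_{(i,i')\in\Psi,\ i'\le j}(1-t\,y_{i'}/y_i)}\;
\prod_{i\le j}\Pi_{1-j,\,b(i,j)}(y_i)\,.
\]
This is clear for $j=0$. To pass from $j-1$ to $j$, write $-\eta_{1-j}=-\eta_{-j}+x_{1-j}$, and let $i<j$. If $(i,j)\in\Psi$, then $b(i,j-1)=n+1-j$ and $b(i,j)=n-j$. Otherwise $b(i,j-1)=b(i,j)$. Since $x_{n+1-j}=t\,x_{1-j}$, we obtain
\[
\Pi_{2-j,\,b(i,j-1)}(y_i)=\Pi_{1-j,\,b(i,j)}(y_i)\,(1-x_{1-j}/y_i)\times
\begin{cases}(1-t\,x_{1-j}/y_i)^{-1}&\text{if }(i,j)\in\Psi,\\ 1&\text{otherwise.}\end{cases}
\]
The interval $[1-j,b(i,j)]$ has at most $n$ elements and contains $[1-j,\la_j+1-j]$. So $\Pi_{1-j,b(i,j)}(y_i)$ is fixed by $s_{1-j},\dots,s_{\la_j-j}$, and so is every symmetric function of $\eta_{-j}$. Applying \eqref{onerow} with $a=1-j$, $b=\la_j+1-j=b(j,j)$ and $y=y_j$ gives the claim for $j$.

For $j=m$ the result has degree zero in the $x$'s. Setting them to zero gives Definition~\ref{def:kschur}.
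\end{proof}

The automorphism $s_i\mapsto s_{-i}$ permutes the Grassmannian elements; let $w_{\bar\la}$ be the image of $w_\la$. The automorphism $t\mapsto t^{-1}$, $x_j\mapsto x_{1-j}$ of $R$ sends $\eta_0$ to $-\eta_0$ and conjugates $\partial_i$ to $-\partial_{-i}$. Proposition~\ref{prop:dd} therefore recovers a duality proved in \cite{Kat25}:
\begin{equation}\label{omega}
s^{(k)}_\la[X;t^{-1}]=t^{e}\,\omega s^{(k)}_{\bar\la}[X;t]\qquad\text{for some } e\in\Z\,.
\end{equation}

\section{Tensor Complexes}\label{sec:tensor}

Let $\E=\C[z^{\pm1}]^n$, with basis $\{e_p\}_{p\in\Z}$ over $\C$ such that $ze_p=e_{p+n}$. Put
\[
\E_i=\operatorname{span}\{e_p:p>i\}\,,\qquad \E^j=\operatorname{span}\{e_p:p\le j\}\,.
\]
A \emph{flag} is a chain $L=(\cdots\supset L_i\supset L_{i+1}\supset\cdots)$ of subspaces with one-dimensional quotients and $zL_i=L_{i+n}$, such that $\E_{-m}\supset L_0\supset\E_m$ and $\dim L_0/\E_m=m$ for large $m$. We identify $w\in\tilde S_n$ with the flag $L_i=\operatorname{span}\{e_{w(p)}:p>i\}$.

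We use the following standard facts \cite{Kum02}. The Iwahori group $I\subset GL_n(\C[[z]])$ is the stabilizer of $\E_\bullet$. The orbit $C_w=Iw$ is an affine space of dimension $\ell(w)$. Its closure $X_w$ is the union of the $C_{w'}$ with $w'\le w$, and $I$ acts on $X_w$ through a connected algebraic group. The stabilizer of $\E^\bullet$ in $GL_n(\C[z^{\pm1}])$ has one orbit $\Omega^u$ through each $u$, and these orbits partition the flags. The set $C_w\cap\Omega^u$ is empty unless $u\le w$, and is a point if $u=w$.

Fix $d\ge0$. All flags below lie in varieties $X_w$ with $\ell(w)\le d$. Choose $N\ge n+2d$ so large that $\E_{N-n}\subset L_n$ for all these flags. We then have vector bundles
\[
\cX_j=L_{j-1}/L_j\quad(j\in\Z)\,,\qquad S_i=L_i/\E_N\quad(0\le i<n)\,.
\]
They are equivariant for the \emph{loop rotation}, in which $\tau\in\C^*$ multiplies $e_p$ by $\tau^{\lfloor p/n\rfloor}$. Let $t$ denote the standard character of $\C^*$, and $\chi_t$ the equivariant Euler characteristic. Multiplication by $z$ has weight one, so $\cX_{j+n}\cong t\otimes\cX_j$. For $\gamma\in\N^n$ write $\cX^\gamma=\bigotimes_{j=1}^n\cX_j^{\gamma_j}$.

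Let $w$ have length $d$ and chosen word $(i_1,\dots,i_d)$. The Bott-Samelson variety $Z_w$ consists of the sequences of flags $(L^0=\E_\bullet,L^1,\dots,L^d)$ with $L^r_j=L^{r-1}_j$ for $j\not\equiv i_r$. It is a tower of $d$ bundles with fiber $\mathbb P^1$. The map $Z_w\to X_w$ given by $L^d$ is an isomorphism over $C_w$, and we pull bundles back along it without changing notation. Set
\[
\cU_w=\bigotimes_{r=1}^d\bigl(L^r_{i_r-1}/L^r_{i_r}\bigr)^{-1}.
\]

\begin{defn}
Let $\cC_e$ be the smallest full subcategory of the bounded derived category of coherent sheaves on $Z_w$ that contains all $\cX^\gamma$ with $|\gamma|\le e$ and is closed under shifts, cones and direct summands. No equivariance is required. Note that $\cC_e\otimes\cC_{e'}\subset\cC_{e+e'}$.
\end{defn}

\begin{lma}\label{lma:kill}
On $Z_w$ the following hold.
\begin{enumerate}
\item $H^*(Z_w,\cU_w\otimes K)=0$ for every $K\in\cC_{d-1}$.
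\item $\chi_t(Z_w,\cU_w\otimes\cX^\gamma)=\partial_w x^\gamma$ if $|\gamma|=d$.
\item Each $S_i$ lies in $\cC_1$.
\end{enumerate}
\end{lma}

\begin{proof}
Let $i=i_d$ and let $\pi$ forget $L^d$. Then $\pi$ is the bundle of rank one quotients of $B=L_{i-1}/L_{i+1}$. We have $\cX_i=\mathcal O(1)$ and $\cX_i\otimes\cX_{i+1}=\det B$, and $\cX_j$ is a pullback for $j\not\equiv i,i+1$. For $a,b\ge0$,
\[
R\pi_*\bigl(\cX_i^{a-1}\otimes\cX_{i+1}^{b}\bigr)=
\begin{cases}
\Sym^{a-b-1}B\otimes(\det B)^b& a>b,\\
0&a=b,\\
\Sym^{b-a-1}B\otimes(\det B)^a\,[-1]& a<b.
\end{cases}
\]
Thus $R\pi_*(\cX_i^{-1}\otimes\cX^\gamma)$ is, up to shift, filtered by monomials of degree $|\gamma|-1$ in the line bundles of $L^{d-1}$. Its equivariant class is $\partial_ix^\gamma$, and it is zero if $\gamma=0$. Induction on $d$ gives 1 and 2.

The endomorphism $z$ of $S_i$ has as kernel the trivial bundle $\E_{N-n}/\E_N$, and as cokernel $L_i/L_{i+n}$. So its cone is in $\cC_1$, and hence so is the cone of every power $z^m$. For large $m$ we have $z^m=0$, and the cone is $S_i\oplus S_i[1]$. This gives 3.
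\end{proof}

Let $\Gamma$ be the quiver formed by two paths with the same endpoints,
\[
b_0\to b_1\to\dots\to b_n\,,\qquad b_0\xrightarrow{\ z\ }a_{n-1}\to\dots\to a_1\to b_n\,.
\]
It has no oriented cycle. A flag $L$ gives two representations of $\Gamma$:
\[
\begin{array}{ll}
S(a_i)=L_i/\E_N\,,&\qquad S(b_j)=L_0/\E_N\,,\\[2pt]
V(a_i)=L_i\cap\E^N,&\qquad V(b_j)=L_0\cap\E^{N-n+j}.
\end{array}
\]
The marked arrow acts by $z$ and the others by inclusions. The natural map $V\to S$ is injective. Its cokernel is zero at $a_i$ and is $\E/(\E_N+\E^{N-n+j})$ at $b_j$. So $V\subset S$ are representations in vector bundles, and the quotient at each vertex is a trivial bundle. The representation $V$ detects the orbits $\Omega^u$, whereas $S$ is $I$-equivariant.

\begin{defn}
A \emph{tensor complex of degree $e$} is a bounded complex $F$ of functors on representations $M$ of $\Gamma$, of the following form.
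\begin{enumerate}
\item Each term is a finite sum of functors $t^m\otimes\bigotimes_v\Sch_{\rho^v}M(v)$ with $\sum_v|\rho^v|=e$. Here $v$ runs over the vertices, and the Schur functor $\Sch_\rho$ is cut out of a tensor power by a Young idempotent.
\item Each component of the differential is a linear combination of operators that apply a path to each tensor factor and permute the factors.
\item A component from a summand with twist $t^m$ to one with twist $t^{m'}$ uses the marked arrow $m-m'$ times.
\end{enumerate}
The \emph{symbol} of $F$ is the element of $R$ obtained from the alternating sum of its terms by replacing $\Sch_\rho M(a_i)$ by $s_\rho[\eta_i]$ and $\Sch_\rho M(b_j)$ by $s_\rho[\eta_0]$.
\end{defn}

A tensor complex can be evaluated on any representation in vector bundles, and $F(S)$ is equivariant for loop rotation.

\begin{lma}\label{lma:compare}
Let $F_1,\dots,F_m$ be tensor complexes with symbols $f_1,\dots,f_m$, whose degrees add up to $d=\ell(w)$.
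\begin{enumerate}
\item For each $r$, let $V_r\subset S$ be a subrepresentation on $Z_w$ whose quotient at every vertex is a trivial bundle. Then
\[
H^*\Bigl(Z_w,\ \cU_w\otimes\bigotimes_rF_r(V_r)\Bigr)\cong H^*\Bigl(Z_w,\ \cU_w\otimes\bigotimes_rF_r(S)\Bigr).
\]
\item The right side has equivariant Euler characteristic $\partial_w(f_1\cdots f_m)$. If all $F_r$ equal $F$, with symbol $f$, and $|\rho|=m$, then $\chi_t(Z_w,\cU_w\otimes\Sch_\rho F(S))=\partial_w\,s_\rho[f]$.
\end{enumerate}
\end{lma}

\begin{proof}
The bundles $S(v)$ and $V_r(v)$ lie in $\cC_1$. Consider a product of $d$ bundles $V_r(v)$ inside the corresponding product of bundles $S(v)$. The quotient is filtered by products in which one factor is trivial and the others lie in $\cC_1$, so it lies in $\cC_{d-1}$. Passing to summands, the map $\bigotimes F_r(V_r)\to\bigotimes F_r(S)$ is termwise injective with cokernel in $\cC_{d-1}$. Now 1 follows from Lemma~\ref{lma:kill}.

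For 2, map $R$ to $K^{\C^*}(Z_w)\otimes_{\Z[t^{\pm1}]}\Q(t)$ by $x_j\mapsto[\cX_j]$. This carries $p_r[\,\cdot\,]$ to the $r$th Adams operation. The kernel and cokernel of $z:t\otimes S_i\to S_i$ show that $[S_i]$ is the image of $\eta_i+\kappa$ for some $\kappa\in\Q(t)$. Hence $[F_r(S)]$ is the image of $f_r$ plus terms of lower degree in the $x$'s, and $[\Sch_\rho F(S)]$ is the image of $s_\rho[f]$ plus such terms. Apply Lemma~\ref{lma:kill} again.
\end{proof}

\section{Affine Schubert Complexes}\label{sec:complex}

All the representations $V(L)$ have the same dimension vector $\beta$, and $\beta_v\ge N-n\ge2d$. Let $\mathcal R$ be the affine space of representations of $\Gamma$ on the spaces $\C^{\beta_v}$, and let $G=\prod_vGL(\beta_v)$. Recall that the normal space at $M$ to the $G$-orbit of $M$ is $\Ext^1(M,M)$. For $\ell(u)\le d$, let $O_u$ be the orbit of $V(u)$.

We compute these groups on the weighted projective line with weight $n$ at $0$ and at $\infty$. A vector bundle on it is a free $\C[z^{\pm1}]$-module of finite rank, together with a periodic chain of $\C[z]$-lattices and a periodic chain of $\C[z^{-1}]$-lattices. Thus a flag gives a bundle $\mathcal E(L)=(\E,L_\bullet,\E^\bullet)$, and $\mathcal E(L)\cong\mathcal E(u)$ exactly when $L\in\Omega^u$. Given two bundles, let $\mathfrak g$ be the space of $\C[z^{\pm1}]$-linear maps between them. Let $\mathfrak p^+$ and $\mathfrak p^-$ consist of the maps that respect the first and the second chains. The \v Cech complex gives
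\begin{equation}\label{cech}
\Hom=\mathfrak p^+\cap\mathfrak p^-,\qquad \Ext^1=\mathfrak g/(\mathfrak p^++\mathfrak p^-)\,.
\end{equation}
By the tilting theorem of \cite{GL87}, the derived category of coherent sheaves on this curve is equivalent to that of representations of $\Gamma$. After a twist, the equivalence sends $\mathcal E(L)$ to the complexes $L_i\oplus\E^j\to\E$, for the pairs $(i,j)$ that occur in the definition of $V$. These maps are onto by our choice of $N$, so $\mathcal E(L)$ is sent to $V(L)$. Therefore \eqref{cech} also computes $\Hom$ and $\Ext^1$ for the representations $V(L)$ and their summands.

\begin{lma}\label{lma:orbits}
Let $\ell(u)\le d$ and $\ell(w)\le d$.
\begin{enumerate}
\item We have $V(L)\in O_u$ if and only if $L\in\Omega^u$, and $O_u$ has codimension $\ell(u)$.
\item We have $V(u)=M_1\oplus\dots\oplus M_n$, where $\Hom(M_r,M_s)=0$ for $r<s$ and $\Ext^1(M_r,M_s)=0$ for $r\ge s$.
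\item The map from $C_w$ to $\mathcal R$, defined locally by trivializing $V$, is transverse to every orbit. In particular $C_w\cap\Omega^u$ is empty or smooth of codimension $\ell(u)$ in $C_w$.
\end{enumerate}
\end{lma}

\begin{proof}
The first assertion of 1 follows from the equivalence. The bundle $\mathcal E(u)$ is the sum of the line bundles $\C[z^{\pm1}]e_{u(r)}$ for $1\le r\le n$. A basis of $\mathfrak g$ is given by the maps that send $e_{u(r)}$ to $e_{u(p)}$, with $p\in\Z$, and kill the other summands. The space $\mathfrak p^+$ is spanned by those with $p\ge r$, and $\mathfrak p^-$ by those with $u(p)\le u(r)$. So $\Ext^1$ has a basis indexed by the pairs in \eqref{length}, which completes the proof of 1.

A basis element of $\Ext^1$ has $u(p)-p>u(r)-r$. A basis element of $\Hom$ between distinct summands has $u(p)-p<u(r)-r$. Numbering the summands in weakly increasing order of $u(r)-r$ gives 2.

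Let $\mathfrak i\subset\mathfrak g$ consist of the maps preserving $\E_\bullet$. For $L\in C_w$ and $\xi\in\mathfrak i$, the first order deformation $(1+\varepsilon\xi)L$ is tangent to $C_w$. Its class in $\Ext^1(V(L),V(L))$ is, up to sign, that of $\xi$ in \eqref{cech}. Since $\mathfrak i+\mathfrak p^-=\mathfrak g$, these classes fill the normal space. This proves 3.
\end{proof}

\begin{prop}\label{prop:complex}
For $\ell(u)\le d$ there is a tensor complex $F_u$ of degree $\ell(u)$ whose value on the universal representation over $\mathcal R$ has the following properties. It is exact off $\overline{O_u}$. Near each point of $O_u$ it is a resolution of the structure sheaf of $O_u$.
\end{prop}

\begin{proof}
\emph{Step 1: a resolution of $\overline{O_u}$}, as in \cite{Rei03}. Let $\mathcal F$ be the product over the vertices of the varieties of partial flags $0=W^0_v\subset\dots\subset W^n_v=\C^{\beta_v}$ in which $Q^r_v=W^r_v/W^{r-1}_v$ has the dimension of $M_r(v)$. Let $Y\subset\mathcal F\times\mathcal R$ be the locus where every $W^r$ is a subrepresentation, and let $q:Y\to\mathcal R$ be the projection. Then $Y$ is a subbundle of the trivial bundle with fiber $\mathcal R$. The quotient bundle $\mathcal N$ is filtered by the bundles $\Hom(Q^r_v,Q^s_{v'})$, for arrows $v\to v'$ and $r<s$. The Euler form of $\Gamma$ and Lemma~\ref{lma:orbits} give
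\begin{equation}\label{codim}
\rk\mathcal N-\dim\mathcal F=\sum_{r<s}\bigl(\dim\Ext^1(M_r,M_s)-\dim\Hom(M_r,M_s)\bigr)=\ell(u)\,.
\end{equation}
So $\dim Y=\dim O_u$.

Each $M_r$ has no self-extensions and hence has a dense orbit. At a general point of $Y$ we therefore have $Q^r\cong M_r$ for all $r$, and the filtration splits because $\Ext^1(M_r,M_s)=0$ for $r>s$. Thus $q(Y)=\overline{O_u}$. Every $G$-orbit in the irreducible variety $q^{-1}(O_u)$ maps onto $O_u$ and so is dense. Hence $q^{-1}(O_u)$ is a single orbit, and the automorphism group of $V(u)$ acts transitively on a finite fiber. That group is connected, so $q$ is an isomorphism over $O_u$.

\emph{Step 2: a complex of polynomial representations.} Consider the line bundles
\[
\Theta_1=\bigotimes_{v\to v'}\ \bigotimes_{r<s}(\det Q^s_{v'})^{\rk Q^r_v},\qquad
\Theta_2=\bigotimes_{v}\ \bigotimes_{r<s}(\det Q^s_{v})^{\rk Q^r_v},\qquad
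\Theta=\Theta_1\otimes\Theta_2^{-1}
\]
on $\mathcal F$. By \cite[Theorems 5.1.2 and 5.4.1]{Wey03}, there is a complex on $\mathcal R$ whose term in cohomological degree $i$ is
\begin{equation}\label{weyman}
\bigoplus_p H^{p+i}\Bigl(\mathcal F,\ \textstyle\bigwedge^p\mathcal N^*\otimes\Theta\Bigr)\otimes\mathcal O_{\mathcal R}
\end{equation}
and whose $i$th cohomology sheaf is $R^iq_*\Theta$. It can be chosen equivariant for $G\times\C^*$, where $\C^*$ scales the marked arrow. By Step 1 it has the two required properties.

We claim that the cohomology groups in \eqref{weyman} are polynomial representations of $G$ of total degree $\ell(u)$. Write weights of the Levi subgroup multiplicatively. Each weight of $\mathcal N^*$ is a ratio of a weight of $Q^r_v$ to a weight of $Q^s_{v'}$, and $\Theta_1$ is the product of all these denominators. So every weight of $\bigwedge^p\mathcal N^*\otimes\Theta_1$ is a monomial of degree $\rk\mathcal N$ with nonnegative exponents. It follows that $\bigwedge^p\mathcal N^*\otimes\Theta$ is filtered by bundles $\bigotimes_{v,s}\Sch_{\mu^{v,s}}Q^s_v$ in which every entry of $\mu^{v,s}$ is at least $-\dim W^{s-1}_v$. By \eqref{codim}, the sum of all the entries is $\ell(u)$.

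Fix $v$, and put $\mu=(\mu^{v,n},\dots,\mu^{v,1})$ and $\delta=(\beta_v-1,\dots,1,0)$. The entries of $\delta$ in the block of $\mu^{v,s}$ are at least $\dim W_v^{s-1}$, so $\mu+\delta$ is nonnegative. By Bott's theorem, the cohomology on the factor $v$ vanishes if $\mu+\delta$ has a repeated entry. Otherwise it is irreducible, with highest weight the decreasing rearrangement of $\mu+\delta$ minus $\delta$. This weight is a partition of $|\mu|$, and the claim follows.

\emph{Step 3: the differentials.} By Step 2, each term is a sum of summands of tensor products of $\ell(u)$ spaces $\C^{\beta_v}$. By the first fundamental theorem of invariant theory, an equivariant polynomial map between two such products is a linear combination of complete contractions. Since $\Gamma$ has no oriented cycle, a contraction applies a path to each factor and permutes the factors. The $\C^*$-equivariance supplies the twists $t^m$.

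These formulas define natural transformations on all representations of $\Gamma$. It remains to see that they square to zero. Every pure tensor in $M(v_1)\otimes\dots\otimes M(v_e)$, with $e=\ell(u)$, is the image of one for the sum $P$ of the indecomposable projectives at $v_1,\dots,v_e$. So it suffices to check on $P$. But $P$ has dimension at most $2e\le\beta_v$ at each vertex, so it is a direct summand of a point of $\mathcal R$, where the square vanishes.
\end{proof}

\section{Coproduct and Hall-Littlewood Expansions}\label{sec:coprod}

\begin{theorem}\label{thm:vanish}
Let $\ell(u_1)+\dots+\ell(u_m)=\ell(w)=d$. Then
\[
H^i\bigl(Z_w,\ \cU_w\otimes F_{u_1}(S)\otimes\dots\otimes F_{u_m}(S)\bigr)=0\qquad\text{for } i\ne0\,.
\]
The dimension of $H^0$ is the number of points of $C_w\cap g_1^{-1}\Omega^{u_1}\cap\dots\cap g_m^{-1}\Omega^{u_m}$ for general $g_1,\dots,g_m\in I$.
\end{theorem}

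\begin{proof}
For $g\in I$, let $V^g$ be the representation with fiber $V(gL)$ at $L$. Since $g$ commutes with $z$ and preserves $\E_N$, it identifies $S(L)$ with $S(gL)$. So $V^g$ is a subrepresentation of $S$ whose quotients are trivial bundles. By Lemma~\ref{lma:compare}, it suffices to compute the cohomology of $\cU_w\otimes K$, where
\[
K=F_{u_1}(V^{g_1})\otimes\dots\otimes F_{u_m}(V^{g_m})\,.
\]

Orbits in the boundary of $O_u$ have codimension greater than $\ell(u)$. So $F_{u_r}(V^{g_r})$ is exact near $L$ unless $g_rL\in\Omega^{u_r'}$, where either $u'_r=u_r$ or $\ell(u'_r)>\ell(u_r)$. Each cell $C_{w'}\subset X_w$ is homogeneous under $I$. By Lemma~\ref{lma:orbits} and Kleiman's theorem \cite{Kle74}, for general $g_r$ each of the finitely many intersections $C_{w'}\cap\bigcap_rg_r^{-1}\Omega^{u'_r}$ is empty or transverse of dimension $\ell(w')-\sum_r\ell(u'_r)$. This number is negative unless $w'=w$ and $u'_r=u_r$ for all $r$.

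Thus $K$ is exact off the finite set in the statement, which lies where $Z_w\to X_w$ is an isomorphism. Near a point of this set, $F_{u_r}(V^{g_r})$ is homotopy equivalent to the Koszul complex on the pullbacks of $\ell(u_r)$ local equations of $O_{u_r}$. By transversality, the $d$ functions so obtained are local coordinates. So $K$ is a resolution of the structure sheaf of the finite set, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $f_u$ be the symbol of $F_u$. Apply Theorem~\ref{thm:vanish} with $m=1$ and with $\ell(u)$ in place of $d$, keeping the same $N$. If $\ell(w)=\ell(u)$, the cohomology is one-dimensional for $w=u$ and zero otherwise. After twisting $F_u$ by a power of $t$, Lemma~\ref{lma:compare} gives $\partial_wf_u=\delta_{uw}$.

So the images $\sigma_u$ of the $f_u$ in $\mathcal H$ are linearly independent. By Bott's formula, $\sum_wq^{\ell(w)}=(1-q^n)/(1-q)^n$, which is the Hilbert series of $\mathcal H$. Hence the $\sigma_u$ form a basis. In each degree it is the basis dual to the $\partial_w$, so it is unique.

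For $\ell(w)=\ell(u)+\ell(v)$ we now have $c_{uv}^w(t)=\partial_w(f_uf_v)$. By Lemma~\ref{lma:compare} and Theorem~\ref{thm:vanish}, this is the character of loop rotation on
\begin{equation}\label{space}
H^0\bigl(Z_w,\ \cU_w\otimes F_u(S)\otimes F_v(S)\bigr)\,.
\end{equation}
It therefore lies in $\N[t^{\pm1}]$. Its value at $t=1$ counts a transverse triple intersection, and this number is the Schubert structure constant (see \cite{KN98}). Finally, $\Sch_\rho F_u(S)$ is a direct summand of $F_u(S)^{\otimes|\rho|}$. So its twisted cohomology is also concentrated in degree zero, with character $\partial_w\,s_\rho[f_u]$.
\end{proof}

\begin{theorem}\label{thm:coprod}
For every $\la\in\Pk$, the expansion \eqref{coprod} holds with $g^\la_{\mu\nu}(t)=c^{w_\la}_{w_\mu w_\nu}(t)\in\N[t]$.
\end{theorem}

\begin{proof}
If $w$ is not Grassmannian, it has a reduced word ending in a letter $i\not\equiv0$, and $\partial_i$ kills $f[-\eta_0]$. By Proposition~\ref{prop:dd}, every symmetric function $f$ therefore satisfies
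\[
f[-\eta_0]=\sum_{\mu\in\Pk}\langle s^{(k)}_\mu,f\rangle\,\sigma_{w_\mu}\qquad\text{in }\mathcal H\,.
\]
Multiplying two such identities and taking the coefficient of $\sigma_{w_\la}$ gives
\[
\langle s^{(k)}_\la,ff'\rangle=\sum_{\mu,\nu\in\Pk}c^{w_\la}_{w_\mu w_\nu}(t)\,\langle s^{(k)}_\mu,f\rangle\,\langle s^{(k)}_\nu,f'\rangle
\]
for all $f$ and $f'$. The coproduct is adjoint to the product, so this is \eqref{coprod}.
\end{proof}

\begin{exmpl}
For $k=2$ we have $s^{(2)}_{111}=s_{111}+t\,s_{21}$ and $s^{(2)}_{21}=s_{21}+t\,s_3$. The part of the coproduct of $s^{(2)}_{222}$ in bidegree $(3,3)$ is
\[
s^{(2)}_{111}\otimes s^{(2)}_{111}
+t^2\bigl(s^{(2)}_{21}\otimes s^{(2)}_{111}+s^{(2)}_{111}\otimes s^{(2)}_{21}\bigr)
+(1+2t+2t^2+t^3+t^4)\,s^{(2)}_{21}\otimes s^{(2)}_{21}\,.
\]
The last coefficient refines an intersection of seven points.
\end{exmpl}

The $s^{(k)}_\la$ are a basis for the span of the modified Hall-Littlewood polynomials $H_\mu[X;t]$ with $\mu\in\Pk$ \cite{BMPS19}. Write $H_\mu=\sum_\la K^{(k)}_{\la\mu}(t)\,s^{(k)}_\la$. Let $P_\mu[X;t]$ be the Hall-Littlewood basis dual to the $H_\mu$, and set
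\[
\mathfrak S^{(k)}_\la[X;t]=\sum_{\mu\in\Pk}K^{(k)}_{\la\mu}(t)\,P_\mu[X;t]\,.
\]
At $t=1$ these are the dual $k$-Schur functions. Since $\langle s^{(k)}_\la,\mathfrak S^{(k)}_\mu\rangle=\delta_{\la\mu}$, Theorem~\ref{thm:coprod} has the following dual form.

\begin{cor}
Modulo the span of the $P_\rho$ with $\rho_1>k$,
\[
\mathfrak S^{(k)}_\mu[X;t]\ \mathfrak S^{(k)}_\nu[X;t]=\sum_{\la\in\Pk}g^\la_{\mu\nu}(t)\,\mathfrak S^{(k)}_\la[X;t]\qquad\text{with}\quad g^\la_{\mu\nu}(t)\in\N[t]\,.
\]
\end{cor}

\section{Product Expansions}\label{sec:prod}

To prove \eqref{prod} we turn the complexes of \S\ref{sec:complex} into complexes of modules. Let $\Sigma_d$ be the symmetric group and $A=\C[z_1,\dots,z_d]\rtimes\Sigma_d$, graded by $\deg z_i=1$. Write $\ch M$ for the graded Frobenius character of an $A$-module $M$.

\begin{defn}
A finite-dimensional graded $A$-module $M$ is a \emph{$k$-row module} if every irreducible representation of $\Sigma_d$ in $\Tor_*^{\C[z_1,\dots,z_d]}(M,\C)$ is indexed by a partition with at most $k$ rows.
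\end{defn}

Up to a sign twist, this is the condition studied in \cite{Che10,Kat25}. Let $M^\dagger$ be the graded dual of $M$, made a left module by the anti-involution $z_i\mapsto z_i$, $\pi\mapsto\operatorname{sgn}(\pi)\pi^{-1}$. Self-duality of the Koszul complex shows that $M^\dagger$ is a $k$-row module whenever $M$ is.

Let $\la\in\Pk$ have size $d$, and abbreviate $Z_\la=Z_{w_\la}$ and $\cU_\la=\cU_{w_\la}$. The algebra $A$ acts on $S_0^{\otimes d}$, with $z_i$ acting by $z$ on the $i$th factor. So
\[
N_\la=H^d(Z_\la,\ \cU_\la\otimes S_0^{\otimes d})
\]
is an $A$-module, graded by loop rotation.

\begin{lma}\label{lma:N}
The bundle $\cU_\la\otimes S_0^{\otimes d}$ has no cohomology outside degree $d$. The module $N_\la$ is a $k$-row module, and $\ch N_\la=\omega s^{(k)}_\la$.
\end{lma}

\begin{proof}
The bundle $S_0$ is a rank $N$ subbundle of a trivial bundle. Take $d$ general linear maps from the fiber of that trivial bundle to $\C^N$. They give $d$ complexes $S_0\to\mathcal O^N$ in degrees $0$ and $1$, whose determinants have finitely many common zeros. The tensor product of these complexes has length $d$ and cohomology of finite length on a smooth $d$-fold. By the acyclicity lemma \cite[Lemma 20.11]{Eis95}, it is exact except in degree $d$. All its terms other than $S_0^{\otimes d}$ lie in $\cC_{d-1}$, so Lemma~\ref{lma:kill} gives the first claim.

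By Lemma~\ref{lma:compare} and Proposition~\ref{prop:dd}, the coefficient of $s_\rho$ in $\ch N_\la$ is
\[
(-1)^d\,\partial_{w_\la}s_\rho[\eta_0]=\partial_{w_\la}s_{\rho'}[-\eta_0]=\langle s^{(k)}_\la,s_{\rho'}\rangle\,.
\]

Let $K$ be the complex $z:S_0\to S_0$, in degrees $-1$ and $0$. Then $K^{\otimes d}$ is the Koszul complex of $z_1,\dots,z_d$ on $S_0^{\otimes d}$. By the first claim, $\Tor_*(N_\la,\C)$ is the cohomology of $\cU_\la\otimes K^{\otimes d}$. The map $K\to L_0/L_n$ has a shifted trivial bundle as its cone. So we may replace $K^{\otimes d}$ by $(L_0/L_n)^{\otimes d}$, compatibly with $\Sigma_d$. The multiplicity space of the irreducible $\rho$ is then the cohomology of $\cU_\la\otimes\Sch_\rho(L_0/L_n)$.

This bundle is zero if $\rho$ has more than $n$ rows. The line bundle $\det(L_0/L_n)$ is unchanged at each step of the tower, so it is trivial. If $\rho$ has exactly $n$ rows, $\Sch_\rho(L_0/L_n)$ therefore lies in $\cC_{d-n}$, and the cohomology vanishes.
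\end{proof}

\begin{lma}\label{lma:C}
For each $\nu\in\Pk$ of size $d$, there is a bounded complex $B_\nu$ of finitely generated graded projective right $A$-modules with the following property. The complex $B_\nu\otimes_AN_\la$ is exact for $\la\ne\nu$. For $\la=\nu$, its cohomology is $\C$, in cohomological and internal degree zero.
\end{lma}

\begin{proof}
We repeat \S\ref{sec:complex} on the affine Grassmannian, keeping only the lattice $L_0$. The weight at $0$ becomes $1$. The quiver loses the vertices $a_i$, and its marked arrow goes from $b_0$ to $b_n$. The cells and the orbits $\Omega^u$ are indexed by Grassmannian $u$.

The only change is in the proof of Lemma~\ref{lma:orbits}, where $\mathfrak p^+$ is now spanned by the maps with $p\ge1$. Since $u(1)<\dots<u(n)$, the basis of $\Ext^1$ is again indexed by the pairs in \eqref{length}. Let $M_r$ be the summand generated by $e_{u(r)}$, and let $p\equiv s$. Then $u(p)\ge u(s)$ for $p\ge1$, and $u(p)<u(s)$ for $p\le0$. So $\Hom(M_r,M_s)=0$ for $r<s$ and $\Ext^1(M_r,M_s)=0$ for $r\ge s$, as before.

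The map from $Z_\la$ to the Grassmannian is an isomorphism over the cell of $w_\la$, and the other cells in its image have smaller dimension. The proofs of Proposition~\ref{prop:complex} and of Theorem~\ref{thm:vanish} with $m=1$ thus give a tensor complex $F$ of degree $d$ such that $\cU_\la\otimes F(S)$ has cohomology of dimension $\delta_{\la\nu}$, in degree zero.

The representation $S$ now has $S_0$ at every vertex and the identity on every unmarked arrow. So the terms of $F(S)$ are cut out of $S_0^{\otimes d}$ by idempotents of $\C\Sigma_d$, and its differentials are matrices over $A$. These matrices compose to zero on the $d$th tensor power of every $\C[z]$-module, and hence in $A$. Thus $F(S)=B\otimes_AS_0^{\otimes d}$ for a complex $B$ of projectives. By Lemma~\ref{lma:N}, the cohomology of $\cU_\la\otimes F(S)$ is that of $B[-d]\otimes_AN_\la$. Take $B_\nu$ to be $B[-d]$, with its grading shifted suitably.
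\end{proof}

\begin{prop}\label{prop:row}
If $M$ is a $k$-row module, then $\omega\ch M$ is an $\N[t^{\pm1}]$-combination of $k$-Schur functions.
\end{prop}

\begin{proof}
Call a family of $k$-row modules \emph{full} if each irreducible representation of $\Sigma_d$ with at most $k$ rows, with the $z_i$ acting by zero, is a quotient of some member. The piece of lowest degree of a graded module is a quotient. So the $N_\la$ form a full family, because $\ch N_\la=s_{\la'}+O(t)$. By \eqref{omega}, so do the $N_\la^\dagger$.

Let $B$ be a bounded complex of finitely generated graded projective right $A$-modules. We claim that if $B\otimes_AM$ has no cohomology in positive degrees for all $M$ in a full family, then the same holds for every $k$-row module $M$.

Let $\epsilon\in\C\Sigma_d$ be the sum of the central idempotents of the irreducibles with at most $k$ rows. The minimal projective resolution of a $k$-row module consists of sums of summands of $A\epsilon$. Hence
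\[
B\otimes_AM\simeq B\epsilon\otimes^{\mathbf L}_{\epsilon A\epsilon}\epsilon M\,.
\]
If $B\epsilon$ is exact there is nothing to prove. Otherwise, let $j$ be maximal with $H=H^j(B\epsilon)\ne0$. Then $B\otimes_AM$ has no cohomology above degree $j$, and its cohomology in degree $j$ is $H\otimes_{\epsilon A\epsilon}\epsilon M$. The graded module $H$ is bounded below, so it has a simple quotient, which is an irreducible representation with at most $k$ rows. Some member $M$ of the full family maps onto the matching left module, and then $H\otimes\epsilon M\ne0$. Hence $j\le0$, which proves the claim.

Apply the claim to $B_\nu$ and the family $\{N_\la\}$. Next let $B_\nu^\dagger=\Hom_A(B_\nu,A)$, made a complex of right modules by the anti-involution above. Then $B^\dagger_\nu\otimes_AM^\dagger$ is the linear dual of $B_\nu\otimes_AM$, so the claim also applies to $B_\nu^\dagger$ and the family $\{N_\la^\dagger\}$. Together these show that $B_\nu\otimes_AM$ has cohomology only in degree zero, for every $k$-row module $M$. Its graded Euler characteristic is therefore in $\N[t^{\pm1}]$.

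The minimal resolution shows that $\ch M$ lies in the $\Q(t)$-span of the $s_\rho[X/(1-t)]$, where $\rho$ has at most $k$ rows. The $\ch N_\la$ lie in this span and are independent, so by counting they form a basis. The Euler characteristic of $B_\nu\otimes_AM$ is a $\Q(t)$-linear function of $\ch M$. By Lemma~\ref{lma:C}, it is the coefficient of $\ch N_\nu=\omega s^{(k)}_\nu$.
\end{proof}

\begin{theorem}\label{thm:prod}
For $\la\in\Pk$ and $\mu\in\mathcal P^l$, the product $s^{(k)}_\la[X;t]\,s^{(l)}_\mu[X;t]$ is an $\N[t]$-combination of $(k+l)$-Schur functions.
\end{theorem}

\begin{proof}
Construct $N_\la$ using $k$ and $N_\mu$ using $l$. Let $M$ be induced from $N_\la\boxtimes N_\mu$ along $\Sigma_{|\la|}\times\Sigma_{|\mu|}\subset\Sigma_{|\la|+|\mu|}$. Then $\omega\ch M=s^{(k)}_\la s^{(l)}_\mu$. By the K\"unneth formula, $\Tor_*(M,\C)$ is induced from $\Tor_*(N_\la,\C)\boxtimes\Tor_*(N_\mu,\C)$. By the Littlewood-Richardson rule, its constituents have at most $k+l$ rows. Now apply Proposition~\ref{prop:row} with $k+l$ in place of $k$.
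\end{proof}

\begin{exmpl}
With $k=l=1$,
\[
s^{(1)}_{11}\,s^{(1)}_1=(s_{11}+t\,s_2)\,s_1=s_{111}+(1+t)\,s_{21}+t\,s_3=s^{(2)}_{111}+s^{(2)}_{21}\,.
\]
\end{exmpl}

\section{Related and Future work}

The action of $\tilde S_n$ on $R$ is the deformed reflection representation used in \cite{Eli17}. Several ideas in our proof have precedents in finite type. Complexes of polynomial functors supported on degeneracy loci were built in \cite{Sam11} from the Schubert functors of Kra\'skiewicz and Pragacz. Tensor products and plethysms of those functors were studied in \cite{Wat15}. The identification of an intersection number with the dimension of a space of invariants appears in \cite{Bel04,DSW07}.

The proposal to study $k$-Schur functions through $A$-modules is due to Chen and Haiman \cite{Che10}. Modules with character $s^{(k)}_\la$ that satisfy the homological condition of \S\ref{sec:prod}, up to the sign twist, were constructed by Kato \cite{Kat25}. He also obtains, assuming a further conjecture, a filtration of every such module by these. Proposition~\ref{prop:row} concerns only characters and needs no such assumption.

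Our proofs give no combinatorial rule, and we do not address the comparison of $s^{(k)}_\la$ with the tableau atoms of \cite{LLM03}. A rule for $c^w_{uv}(t)$ would include one for multiplying Schubert polynomials. A more accessible problem is to find bases of the spaces \eqref{space} in special cases, indexed by chains in the strong order and graded by a spin statistic as in \cite{LLMS10,DM12}.

\end{document}
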